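\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\I}{I}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Bound entanglement of almost maximal cost]{Bound entanglement of almost maximal cost in a large subspace of a tensor product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Entanglement cost, positive partial transpose, compressions, mutually unbiased bases, decoupling}

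\begin{abstract}
For every large integer $d$, we construct a subspace of $\C^d\otimes\C^d$ of dimension $d^{2-o(1)}$ whose tensor powers, of all orders, contain only vectors of almost maximal entropy. We deduce that there are states on $\C^d\otimes\C^d$ with positive partial transpose, entanglement cost $(1-o(1))\log d$ and mutual information $O((\log\log d)^3)$. Thus the separation found by Hayden, Leung and Winter for the entanglement of formation also occurs for the entanglement cost, even among bound entangled states.

The proof combines an estimate for compressions with matrix coefficients, convex duality, randomness extraction and the stabilizer formalism. Along the way we obtain a decoupling theorem for a small family of Clifford unitaries, valid for an auxiliary system of any dimension.
\end{abstract}

\maketitle

\section{Introduction}

Hayden, Leung and Winter \cite{hlw} discovered that a random subspace of $\C^d\otimes\C^d$ can have dimension $d^{2-o(1)}$ and still contain only vectors that are almost maximally entangled. The normalized projection onto such a subspace has entanglement of formation close to $\log d$, the largest possible value, while its mutual information is $o(\log d)$. However, the rate at which entanglement is consumed in preparing a state is the entanglement cost $E_C$, which is the regularization of the entanglement of formation. As they pointed out, their examples show either a drastic failure of additivity or a drastic irreversibility. Additivity is now known to fail \cite{hastings}, and by arbitrarily large amounts \cite{wang,clw}. This leaves the question whether a state with negligible mutual information can have almost maximal cost.

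We answer this question positively, and we show that the state can also be taken bound entangled. Here is a short form of the result; the quantitative one is Theorem \ref{thm:main}.

\begin{theorem}\label{thm:short}
There are states $\rho_d$ on $\C^d\otimes\C^d$ with positive partial transpose such that, as $d\to\infty$,
$$E_C(\rho_d)=(1-o(1))\log d\qquad\text{and}\qquad I(\rho_d)=O\big((\log\log d)^3\big),$$
where $I$ denotes the mutual information between the two factors.
\end{theorem}

To leading order, $\rho_d$ is as expensive as a maximally entangled state, yet no entanglement can be distilled from it \cite{hhh}. The theorem rests on the following fact about subspaces, in which the error term does not depend on the tensor power.

\begin{theorem}\label{thm:short-subspace}
There are subspaces $V_d\subset\C^d\otimes\C^d$ of dimension $d^{2-o(1)}$ such that, for every $r\geq1$, every unit vector of $V_d^{\otimes r}$ has entropy of entanglement at least $r(1-o(1))\log d$.
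\end{theorem}

Let us compare this with earlier work. Bound entangled states have positive cost \cite{vc,yhhs} and can have Schmidt number proportional to $d$ \cite{hllm}, but these results do not give a cost close to $\log d$. The locking (or flower) states of \cite{locking}, recently revisited in \cite{sen-lami}, have a small distillable entanglement and a cost of order $\log d$. Their cost comes close to $\log d$ if many bases are used in place of two. However, these states are maximally correlated, so they have a non-positive partial transpose and a mutual information at least as large as their cost. The antisymmetric state separates the cost from the squashed entanglement \cite{csw}, but not from the mutual information. For random subspaces, bounds valid for all tensor powers were obtained in \cite{montanaro,fn}. They go through R\'enyi entropies of order at least two, and we recall in Section \ref{sec:prelim} why bounds of that kind stop at the mutual information. Collins and Youn \cite{cy} control all tensor powers in an infinite dimensional free model. We know of no earlier family for which $E_C/I$ was shown to be unbounded, or which has positive partial transpose and $E_C/\log d\to1$.

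Part of our argument resembles the method of Belinschi, Collins and Nechita \cite{bcn}. To find the reduced states of the vectors of a subspace, they fix a test on the first factor, estimate its compression to the subspace, and conclude by convex duality. They find in particular that a test of small rank compresses to an operator whose norm is close to the relative dimension of the subspace. To handle tensor powers we need tests that also act on an auxiliary space of unbounded dimension. The norm estimate is then false, because of vectors that are maximally entangled with the auxiliary space. Our first technical result (Proposition \ref{prop:compression}) shows that these vectors are the only obstruction, if mutually unbiased bases are used in place of free projections.

The estimate is amplified with a randomness extractor and then iterated. This scheme follows Fawzi, Hayden and Sen \cite{fhs}, who treated the case with no auxiliary space. It leads to a statement that may be useful elsewhere.

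\begin{theorem}\label{thm:short-decoupling}
Let $m=J\beta$ be large, where $J\leq\beta$ are positive integers, and let $B$ and $B'$ consist of $m$ qubits each. There is a family of at most $2^{200J\log^2m}$ Clifford unitaries $U_\theta$ on $B\otimes B'$ such that, for every space $R$ and every state $\rho$ on $B\otimes B'\otimes R$,
$$\E_\theta\, H(B|R)_{U_\theta\rho U_\theta^*}\geq (1-35/J)\,m-I(X:R)_\rho .$$
Here $X$ is the outcome of measuring $B\otimes B'$ in the computational basis.
\end{theorem}

For comparison, the spectral constructions of extractors that allow a quantum auxiliary system need a number of random bits at least of the order of the output size \cite{bfw,bfss}. The coefficient $1$ in front of $I(X:R)$ is essential for us. It allows an induction on the tensor power, of the kind used in \cite{yhhs,winter-yang}.

Finally, we consider the channel attached to $V_d$. We show that Winter's lower bound on the environment-assisted classical capacity is asymptotically sharp, which he had obtained under a superadditivity conjecture \cite{winter-env}.

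The plan is as follows. Section \ref{sec:setup} fixes the notation. Section \ref{sec:compression} contains the compression estimate and its consequences, which we use in Section \ref{sec:decoupling} to prove Theorem \ref{thm:short-decoupling}. The subspaces and the states are constructed in Section \ref{sec:main}. Section \ref{sec:properties} deals with capacities and with the questions that remain open.

\section{Setup and notations}\label{sec:setup}

All spaces are finite dimensional, logarithms are in base $2$, and $\E$ denotes a uniform average unless another distribution is specified.

\subsection{Entropy of a vector subspace of a tensor product}

For a unit vector $x\in\C^d\otimes\C^d$, let $H(x)$ be the von Neumann entropy of either of its reduced density matrices. A subspace $V\subset\C^d\otimes\C^d$ has \emph{relative dimension} $\dim V/d^2$. We regard $V^{\otimes r}$ as a subspace of $(\C^d)^{\otimes r}\otimes(\C^d)^{\otimes r}$ and set
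$$h^\infty(V)=\inf_{r\geq1}\ \frac1r\min\{H(x): x\in V^{\otimes r},\ \|x\|=1\}.$$

The \emph{entanglement of formation} $E_F(\rho)$ is the minimum of $\sum_ip_iH(x_i)$ over all convex decompositions $\rho=\sum_ip_i\proj{x_i}$. It is subadditive, and it does not increase on average under local operations and classical communication (LOCC) \cite{bdsw}. The \emph{entanglement cost} is $E_C(\rho)=\lim_r E_F(\rho^{\otimes r})/r$ \cite{hht}. If $\rho$ is supported in $V$, then
\begin{equation}\label{eq:support}
E_F(\rho^{\otimes r})\geq r\,h^\infty(V)\qquad\text{for all } r.
\end{equation}

We write $Y^\Gamma$ for the transpose of $Y$ on the second factor. A positive operator is \emph{separable} if it is a sum of tensor products of positive operators. In that case its partial transpose is positive.

\subsection{Conditional entropy and bounded states}

We use the usual notation $H(A|R)=H(AR)-H(R)$ and $I(A:R)=H(A)-H(A|R)$. We also use the chain rule, data processing, the concavity of $H(A|R)$ and the bound $|H(A|R)|\leq\log\dim A$; see \cite{wilde}. By \cite[Lemma 2]{winter-cont}, any two states on $A\otimes R$ satisfy
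\begin{equation}\label{eq:continuity}
|H(A|R)_\rho-H(A|R)_{\rho'}|\leq\|\rho-\rho'\|_1\log\dim A+2 .
\end{equation}

\begin{definition}
A state $\rho$ on $A\otimes R$ is \emph{$\kappa$-bounded} if $\rho\leq2^\kappa\,\I_A\otimes\sigma$ for some state $\sigma$ on $R$.
\end{definition}

This means that the conditional min-entropy of $A$ given $R$ is at least $-\kappa$. If $A$ consists of $n$ qubits, every state is $n$-bounded, and a maximally entangled state is not $\kappa$-bounded for any $\kappa<n$.

\subsection{Clifford unitaries}

For $z=(u,v)\in\F_2^\beta\times\F_2^\beta$, let $W_z=\mathsf X^u\mathsf Z^v$ be the corresponding Pauli operator on $\beta$ qubits. Averaging the conjugations by all the $W_z$ replaces these qubits by the maximally mixed state. A \emph{Clifford unitary} is a unitary that normalizes the Pauli group. Examples are the controlled-$\mathsf X$ and controlled-$\mathsf Z$ gates. We need two standard facts.

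\begin{enumerate}
\item On $n$ qubits there are $2^n+1$ Clifford unitaries $F_a$ whose bases $e_x^a=F_a^*\ket x$, $x\in\F_2^n$, are \emph{mutually unbiased}: $|\langle e^a_x,e^b_z\rangle|^2=2^{-n}$ for $a\neq b$ \cite{bbrv}.
\item If $U$ is Clifford and $\Omega$ is the standard maximally entangled unit vector, then $(U\otimes\I)\Omega$ is a stabilizer state. The reduced density matrix of a stabilizer state on $j$ of its qubits is $2^{-j}\sum_{g\in\mathcal G}g$, where $\mathcal G$ is the group of stabilizers supported on these qubits \cite{gottesman}.
\end{enumerate}

\section{Unbiased bases and compressions with matrix coefficients}\label{sec:compression}

\subsection{The compression estimate}

Let $P$ be the projection onto a random subspace of $\C^k\otimes\C^n$ of relative dimension $t$, and let $Q$ be a projection of rank $uk$ on $\C^k$, with $t+u<1$. By \cite[Sections 3 and 4]{bcn}, as $n\to\infty$,
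$$\|P(Q\otimes\I)P\|\longrightarrow t+u-2tu+2\sqrt{tu(1-t)(1-u)}.$$
The limit tends to $t$ as $u\to0$. We now prove a counterpart of this fact with matrix coefficients of any size.

Let $A$ consist of $n$ qubits, and fix $L$ of the unitaries $F_a$. The range of the isometry
$$G:A\to\C^L\otimes A,\qquad G\xi=L^{-1/2}\sum_a\ket a\otimes F_a\xi,$$
has relative dimension $t=1/L$. A \emph{test of size $2^k$} with coefficients in $R$ is an operator $Q=\sum_{a,x}\proj a\otimes\proj x\otimes Q^a_x$, where the $Q_x^a$ act on $R$ and satisfy
\begin{equation}\label{eq:test}
0\leq Q_x^a\leq\I,\qquad\sum_xQ^a_x\leq2^k\I\quad\text{for each } a .
\end{equation}
Its compression is
$$G^*QG=\frac1L\sum_aQ^a,\qquad\text{where }Q^a=\sum_x\proj{e^a_x}\otimes Q_x^a.$$
This operator can have norm $1$ even for $k=0$. Indeed, take $R=A$ and let $Q^a_x$ be the projection onto $\overline{e^a_x}$. Then every $Q^a$ fixes the maximally entangled vector. Away from such vectors, we recover the value $t$.

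\begin{proposition}\label{prop:compression}
If $\rho$ is a $\kappa$-bounded state on $A\otimes R$ and $Q$ is a test of size $2^k$, then
$$\Tr(\rho\,G^*QG)\leq t+2^{(2k+\kappa-n)/4}.$$
\end{proposition}

\begin{proof}
Let $a\neq b$. By unbiasedness and \eqref{eq:test},
$$\Tr_A(Q^aQ^bQ^a)=2^{-n}\sum_xQ_x^a\Big(\sum_zQ^b_z\Big)Q^a_x\leq2^{2k-n}\I .$$
The Cauchy--Schwarz inequality, together with $(Q^b)^2\leq Q^b$ and $\rho\leq2^\kappa\I\otimes\sigma$, gives
$$|\Tr(\rho\,Q^aQ^b)|^2\leq\Tr(\rho\,Q^aQ^bQ^a)\leq2^{2k+\kappa-n}.$$
Put $y=\Tr(\rho\,G^*QG)$ and $c=2^{(2k+\kappa-n)/2}$. Expanding the square and using $(Q^a)^2\leq Q^a$ for the diagonal terms, we get
$$y^2\leq\Tr\big(\rho\,(G^*QG)^2\big)\leq ty+c.$$
Hence $y\leq t+\sqrt c$.
\end{proof}

\subsection{Duality}

As in \cite{bcn}, a bound on all tests locates the reduced states. Write $\rho^a_x=\bra{e^a_x}\rho\ket{e^a_x}$, which is a positive operator on $R$. The second half of the next proof is the smoothing argument of Datta and Renner \cite{datta-renner}.

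\begin{proposition}\label{prop:duality}
Let $\rho$ be $\kappa$-bounded and let $k\geq0$. There are operators $0\leq\tilde\rho_x^a\leq\tau^a$ on $R$, with $\Tr\tau^a\leq2^{-k}$ and $\sum_x\Tr\tilde\rho^a_x\leq1$ for each $a$, such that
$$\E_a\sum_x\|\rho^a_x-\tilde\rho^a_x\|_1\leq3\big(t+2^{(2k+\kappa-n)/4}\big)^{1/2}.$$
\end{proposition}

\begin{proof}
Let $\delta_a\leq1$ be the maximum of $\sum_x\Tr(\rho^a_xQ^a_x)$ under the constraints \eqref{eq:test}. These constraints do not couple different values of $a$. Proposition \ref{prop:compression} therefore gives $\E_a\delta_a\leq t+2^{(2k+\kappa-n)/4}$.

Fix $a$ and drop it from the notation. The semidefinite program defining $\delta$ is strictly feasible. By duality there are $\tau,\Delta_x\geq0$ with
$$\rho_x\leq\tau+\Delta_x,\qquad2^k\Tr\tau+\sum_x\Tr\Delta_x=\delta .$$
In particular $\Tr\tau\leq2^{-k}$. Let $K_x=\tau^{1/2}(\tau+\Delta_x)^{-1/2}$, with the inverse taken on the support. This is a contraction, and $\tilde\rho_x=K_x\rho_xK_x^*$ satisfies $\tilde\rho_x\leq\tau$ and $\Tr\tilde\rho_x\leq\Tr\rho_x$. Since $\I-\operatorname{Re}K_x\geq0$ and the square root is operator monotone,
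$$\Tr\rho_x(\I-\operatorname{Re}K_x)\leq\Tr(\tau+\Delta_x)-\Tr\tau^{1/2}(\tau+\Delta_x)^{1/2}\leq\Tr\Delta_x .$$
It follows that $\|(\I-K_x)\rho_x^{1/2}\|_2^2\leq2\Tr\Delta_x$. Hence
$$\sum_x\|\rho_x-\tilde\rho_x\|_1\leq2\sum_x\|(\I-K_x)\rho_x^{1/2}\|_2\,\|\rho_x^{1/2}\|_2\leq2\sqrt{2\delta}.$$
We conclude by averaging over $a$ and using the concavity of the square root.
\end{proof}

\subsection{Linear extractors}

The next result is Trevisan's extractor \cite{trevisan}, with the weak designs of \cite{rrv}. Its validity for matrix coefficients is due to De, Portmann, Vidick and Renner \cite{dpvr}. We include a proof because we need the maps to be linear and the weights to be subnormalized.

\begin{proposition}\label{prop:extractor}
Let $n,\ell,w$ be positive integers and let $\delta>0$ satisfy $2^w\geq2(n+1)/\delta^2$. There are linear maps $M_y:\F_2^n\to\F_2^\ell$, indexed by $y\in\{0,1\}^{w^2}$, with the following property. If $0\leq\rho_x\leq\tau$ for $x\in\F_2^n$, with $\sum_x\Tr\rho_x\leq1$ and $\Tr\tau\leq2^{-4\ell}$, then
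\begin{equation}\label{eq:extractor}
\E_y\sum_{z\in\F_2^\ell}\Big\|\sum_{x:M_yx=z}\rho_x-2^{-\ell}\sum_x\rho_x\Big\|_1\leq\ell\big(2^{-\ell/2}+\sqrt\delta\big).
\end{equation}
\end{proposition}

\begin{proof}
By Hoeffding's inequality and a union bound, there are vectors $c_u\in\F_2^n$, indexed by $u\in\{0,1\}^w$, such that $|\E_u(-1)^{c_u\cdot x}|\leq\delta$ for all $x\neq0$.

Next we choose sets $S_1,\dots,S_\ell\subset\{1,\dots,w\}^2$, each the graph of a function from $\{1,\dots,w\}$ to itself. If $S_i$ is chosen uniformly and $S_j$ is fixed, then $\E\,2^{|S_i\cap S_j|}=(1+1/w)^w<3$. We can therefore choose the sets successively so that $\sum_{j<i}2^{|S_i\cap S_j|}\leq3\ell$ for every $i$. Define the $i$-th bit of $M_yx$ to be $c_{y|_{S_i}}\cdot x$.

Replacing the bits of $M_yx$ by uniform bits one at a time, we bound the left side of \eqref{eq:extractor} by $\sum_{i=1}^\ell\E_y\,\eta_i(y)$, where
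$$\eta_i(y)=\sum_{z\in\F_2^{i-1}}\Big\|\sum_{x:(M_yx)_{<i}=z}(-1)^{(M_yx)_i}\rho_x\Big\|_1 .$$
Fix $i$ and the bits of $y$ outside $S_i$, and put $u=y|_{S_i}$. For $j<i$, the bit $(M_yx)_j$ depends on only $|S_i\cap S_j|$ bits of $u$. Let $g(x)$ be the table of all its values, for all $j<i$. The function $g$ takes at most $2^{3\ell}$ values, and $(M_yx)_{<i}$ is determined by $u$ and $g(x)$. Thus
$$\eta_i(y)\leq\sum_\gamma\|Y_{\gamma,u}\|_1,\qquad Y_{\gamma,u}=\sum_{x:g(x)=\gamma}(-1)^{c_u\cdot x}\rho_x .$$

Fix $\gamma$, and let $x,x'$ range over $g^{-1}(\gamma)$. Put $\omega=\sum_x\rho_x$, $p_\gamma=\Tr\omega$ and $N_x=\omega^{-1/2}\rho_x\omega^{-1/2}$, so that $N_x\geq0$ and $\sum_xN_x\leq\I$. H\"older's inequality gives $\|Y_{\gamma,u}\|_1^2\leq p_\gamma\|\omega^{-1/4}Y_{\gamma,u}\,\omega^{-1/4}\|_2^2$. Therefore
$$\E_u\|Y_{\gamma,u}\|_1^2\leq p_\gamma\Big(\sum_x\Tr\rho_xN_x+\delta\sum_{x\neq x'}\Tr\rho_xN_{x'}\Big)\leq p_\gamma\big(2^{-4\ell}+\delta p_\gamma\big).$$
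Taking square roots and summing over $\gamma$, we obtain $\E_u\eta_i\leq2^{3\ell/2}2^{-2\ell}+\sqrt\delta$.
\end{proof}

\section{Decoupling with few Clifford unitaries}\label{sec:decoupling}

Throughout this section, $J\leq\beta$ are positive integers and $m=J\beta$ exceeds a sufficiently large absolute constant. Note that $\beta\geq\sqrt m$. We set
$$L=2^{\lceil2\log m\rceil},\qquad w=\lceil14\log m\rceil,\qquad\ell=2\beta,\qquad\delta=m^{-6}.$$
With these values, Section \ref{sec:compression} applies to any number $n$ of qubits between $m$ and $2m$.

\subsection{The unitaries}

Let $A=B\otimes B'$, where $B$ and $B'$ have $m$ qubits each. Split $B$ into blocks $B_1,\dots,B_J$ of $\beta$ qubits. Put $A_i=B_{i+1}\otimes\cdots\otimes B_J\otimes B'$, which has $n_i=2m-i\beta$ qubits.

The $i$-th \emph{round} depends on an index $a$ among $L$ and on a string $y\in\{0,1\}^{w^2}$. It is the following unitary on $B_i\otimes A_i$:
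$$\Big(\sum_{x\in\F_2^{n_i}}W_{M_yx}\otimes\proj x\Big)(\I\otimes F_a).$$
Since $M_y$ is linear, the first factor is a product of controlled-$\mathsf X$ and controlled-$\mathsf Z$ gates, so each round is Clifford. Let $\theta$ be the list of the $J$ pairs $(a,y)$, and let $U_\theta$ be the result of applying the rounds $1,\dots,J$ in this order. The number of values of $\theta$ is $D=2^s$, where $s=J(\log L+w^2)$. Thus
\begin{equation}\label{eq:seed}
D\geq m^2\qquad\text{and}\qquad s\leq200J\log^2m .
\end{equation}
For a state $\rho$ on $A\otimes R$, we abbreviate
$$\mathcal H(\rho)=\E_\theta\,H(B|R)_{U_\theta\rho U_\theta^*}.$$

\subsection{Bounded states}

\begin{proposition}\label{prop:bounded}
If $\kappa\geq0$ and $\rho$ is $\kappa$-bounded, then $\mathcal H(\rho)\geq m-\kappa-34\beta$.
\end{proposition}

\begin{proof}
By the chain rule, $H(B|R)=\sum_iH(B_i|B_{<i}R)$. The rounds after the $i$-th act on $A_i$ alone, so they do not affect the $i$-th term.

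Fix the parameters of the first $i-1$ rounds, and let $\omega$ be the state after them. The inequality $\omega\leq2^\kappa\I_A\otimes\sigma$ still holds. Hence $\omega$ is $(\kappa+i\beta)$-bounded when we view it as a state on $A_i\otimes\hat R$, where $\hat R=B_1\otimes\cdots\otimes B_i\otimes R$.

Call the round \emph{good} if $i\leq J-10-\kappa/(2\beta)$. In that case, with $k=4\ell=8\beta$,
$$2k+(\kappa+i\beta)-n_i\leq-4\beta .$$
Put $\omega^a_x=\bra{e^a_x}\omega\ket{e^a_x}$, so that $\sum_x\omega^a_x=\omega_{\hat R}$. We approximate these operators by Proposition \ref{prop:duality} and apply Proposition \ref{prop:extractor} to the approximations. The approximation error enters twice, and we get
$$\E_{a,y}\sum_z\Big\|\sum_{x:M_yx=z}\omega^a_x-2^{-\ell}\omega_{\hat R}\Big\|_1\leq6\sqrt{m^{-2}+2^{-\beta}}+2\beta\,(2^{-\beta}+m^{-3})\leq\frac{10}m .$$

After the round, the state of $\hat R$ is $\sum_xW_{M_yx}\,\omega^a_x\,W_{M_yx}^*$. Its average distance in trace norm to
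$$2^{-\ell}\sum_zW_z\,\omega_{\hat R}\,W_z^*=2^{-\beta}\I_{B_i}\otimes\,\omega_{B_{<i}R}$$
is therefore at most $10/m$. By \eqref{eq:continuity}, a good round satisfies $\E\,H(B_i|B_{<i}R)\geq\beta-12$.

At most $\kappa/(2\beta)+11$ rounds are not good, and for these we use $H(B_i|B_{<i}R)\geq\beta-2\beta$. Summing over $i$ gives $\mathcal H(\rho)\geq m-12J-\kappa-22\beta$, and $J\leq\beta$.
\end{proof}

\subsection{Arbitrary states}

A general state has parts with different values of $\kappa$. We show that the average loss is paid for by the information that a measurement of $A$ gives about $R$. Let $X$ be the outcome of measuring $A$ in the computational basis. If $R'$ purifies $\rho$, then $RR'$ is in a pure state given $X$. So $H(R|X)=H(R'|X)\leq H(AR)$, that is,
\begin{equation}\label{eq:coherent}
I(X:R)\geq H(R)-H(AR).
\end{equation}
Together with \eqref{eq:seed}, the next result gives Theorem \ref{thm:short-decoupling}.

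\begin{theorem}\label{thm:decoupling}
For every space $R$ and every state $\rho$ on $A\otimes R$,
$$\mathcal H(\rho)+I(X:R)_\rho\geq m-35\beta .$$
\end{theorem}

\begin{proof}
\textbf{Step I.} Assume first that the nonzero eigenvalues of $\rho$ lie in an interval $(\lambda/2,\lambda]$. Then $\rho\leq\lambda\I$, and $\rho$ has rank at most $2/\lambda$.

Let $\Pi_0,\dots,\Pi_{2m}$ be the spectral projections of $\rho_R$ for the following sets: $(\lambda/2,\infty)$ if $j=0$, then $(2^{-j-1}\lambda,2^{-j}\lambda]$ if $0<j<2m$, and $[0,2^{-2m}\lambda]$ if $j=2m$. Put $q_j=\Tr\rho_R\Pi_j$, and $\rho_j=\Pi_j\rho\,\Pi_j/q_j$ when $q_j>0$.

For $j<2m$ we have $\Tr\Pi_j\leq2^{j+1}q_j/\lambda$, and so
$$\rho_j\leq\frac\lambda{q_j}\,\I\otimes\Pi_j\leq2^{j+1}\,\I\otimes\frac{\Pi_j}{\Tr\Pi_j}.$$
Thus $\rho_j$ is $(j+1)$-bounded. This also holds for $j=2m$, because $A$ has $2m$ qubits.

For $j\geq1$, the state $\rho_j$ satisfies $H(R)\geq\log(2^jq_j/\lambda)$ and $H(AR)\leq\log(2/\lambda)$. By \eqref{eq:coherent},
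$$I(X:R)_{\rho_j}\geq j-1+\log q_j,$$
and this inequality is trivial for $j=0$. Adding the bound of Proposition \ref{prop:bounded} and averaging, we get
$$\sum_jq_j\big(\mathcal H(\rho_j)+I(X:R)_{\rho_j}\big)\geq m-34\beta-2-\log(2m+1).$$

The pinching $\rho\mapsto\sum_jq_j\rho_j$ is an average of $2m+1$ conjugations by unitaries on $R$, and it fixes $\rho_R$. It therefore increases $\mathcal H$ by at most $\log(2m+1)$, and it does not increase $I(X:R)$. The $\rho_j$ have orthogonal supports on $R$. So for the pinched state, $\mathcal H$ equals $\sum_jq_j\mathcal H(\rho_j)$ and $I(X:R)$ is at least $\sum_jq_jI(X:R)_{\rho_j}$. We conclude that
\begin{equation}\label{eq:flat}
\mathcal H(\rho)+I(X:R)_\rho\geq m-34\beta-2-2\log(2m+1).
\end{equation}

\textbf{Step II.} Let $\rho$ be arbitrary. Write $\rho=\sum_{b\geq0}p_b\rho^{(b)}$, where $p_b\rho^{(b)}$ is the part of $\rho$ with eigenvalues in $(2^{-b-1},2^{-b}]$. Each state $\rho^{(b)}$ satisfies \eqref{eq:flat}. By concavity, $\mathcal H(\rho)\geq\sum_bp_b\mathcal H(\rho^{(b)})$. Treating $b$ as a classical register, we also have
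$$\sum_bp_bI(X:R)_{\rho^{(b)}}\leq I(X:Rb)\leq I(X:R)_\rho+H(b|R).$$
It remains to bound $H(b|R)$ independently of $\dim R$.

Purify $\rho$ by a space $R'$. Then $b$ is the outcome of measuring on $R'$ the spectral projections of $\rho_{R'}$ for the intervals $(2^{-b-1},2^{-b}]$. Let $a$ be the outcome of the analogous measurement on $R$, with projections $\Lambda_j$. We have $\Tr\Lambda_j\leq2^{j+1}\,\P(a=j)$. Hence, for every integer $u\geq1$,
$$\P(a=j,\ b\geq j+2m+u)\leq2^{-j-2m-u}\Tr(\I_A\otimes\Lambda_j)\leq2^{1-u}\,\P(a=j).$$
The same bound holds with $R$ and $R'$ exchanged. So $\P(|a-b|\geq2m+u)\leq2^{2-u}$, and the mean of $|a-b|$ is at most $2m+4$. The geometric law maximizes the entropy for a given mean, and the sign of $b-a$ adds at most one bit. By data processing,
$$H(b|R)\leq H(b|a)\leq H(b-a)\leq\log(2m+5)+3 .$$
The total loss beyond $34\beta$ is at most $3\log(2m+5)+5$, which is less than $\beta$ for large $m$.
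\end{proof}

\section{Asymptotic behaviour of the entanglement cost}\label{sec:main}

\subsection{A large subspace and statement of the results}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for all large $d$ and all integers $1\leq J\leq\sqrt{\log d}/\log\log d$.
\begin{enumerate}
\item There is a subspace $V\subset\C^d\otimes\C^d$ with
$$\log\dim V\geq2\log d-CJ(\log\log d)^2\quad\text{and}\quad h^\infty(V)\geq(1-C/J)\log d .$$
\item There is a state $\rho$ on $\C^d\otimes\C^d$ with $\rho^\Gamma\geq0$,
$$I(\rho)\leq CJ(\log\log d)^2\quad\text{and}\quad E_C(\rho)\geq(1-C/J)\log d .$$
\end{enumerate}
\end{theorem}

Theorems \ref{thm:short} and \ref{thm:short-subspace} follow by taking $J=\lceil\log\log d\rceil$. With the largest allowed $J$, both $I(\rho)$ and $\log d-E_C(\rho)$ are $O(\sqrt{\log d}\,\log\log d)$.

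We keep the notation of Section \ref{sec:decoupling}. A Hamming ball of radius $4s$ in $\{0,1\}^{16s}$ has at most $2^{13s}$ points. We can therefore choose greedily words $c(\theta)\in\{0,1\}^{16s}$, one for each of the $2^s$ values of $\theta$, at pairwise distance at least $4s$. Consider the self-adjoint two-qubit unitary
$$T=\sum_{i,j\in\{0,1\}}(-1)^{ij}\ket{ij}\bra{ji}.$$
Let $\Sigma$ and $\Sigma'$ consist of $16s$ qubits each, and let $T_\theta=\bigotimes_lT^{c_l(\theta)}$, where the $l$-th factor acts on the $l$-th qubits of $\Sigma$ and $\Sigma'$. These unitaries serve only to control the partial transpose.

Let $\Theta=\Theta'=\C^D$. We define $V$ as the range of the isometry
$$\iota\,\xi=D^{-1/2}\sum_\theta\ket\theta_\Theta\ket\theta_{\Theta'}\otimes(U_\theta\otimes T_\theta)\,\xi,\qquad\xi\in B\otimes B'\otimes\Sigma\otimes\Sigma'.$$
We view it as a subspace of $(\Theta\otimes B\otimes\Sigma)\otimes(\Theta'\otimes B'\otimes\Sigma')$. Each of the two factors has dimension $d_0=2^{m+17s}$, and $N=\dim V=d_0^2/D^2$. By \eqref{eq:seed}, $\log d_0\leq m^2\leq D$ for large $m$. The normalized projection onto $V$ is
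\begin{equation}\label{eq:rhoV}
\rho_V=\frac1{DN}\sum_{\theta,\theta'}\ket{\theta\theta}\bra{\theta'\theta'}\otimes Y_{\theta\theta'},\qquad Y_{\theta\theta'}=U_\theta U_{\theta'}^*\otimes T_\theta T_{\theta'} .
\end{equation}
Both of its marginals are maximally mixed.

\subsection{Lower bound on the entropy}

\begin{proposition}\label{prop:entropy}
We have $h^\infty(V)\geq m-35\beta-15s$.
\end{proposition}

\begin{proof}
For a state $\omega$ on $A^{\otimes r}$, let $f_r(\omega)$ be the entropy of $B^{\otimes r}$ after applying $U_{\theta_1}\otimes\cdots\otimes U_{\theta_r}$, averaged over independent $\theta_1,\dots,\theta_r$. We claim that $f_r(\omega)\geq r(m-35\beta)$. This is trivial for $r=0$.

For the inductive step, fix $\theta_1,\dots,\theta_{r-1}$ and apply the corresponding unitaries. Let $R$ be the first $r-1$ copies of $B$. Theorem \ref{thm:decoupling}, applied to the last copy of $A$, gives
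$$\E_{\theta_r}H(BR)\geq m-35\beta+H(R)-I(X:R)=m-35\beta+H(R|X).$$
The measurement $X$ acts on the last copy only. Its outcome probabilities $p_x$, and the states $\omega_x$ in which it leaves the first $r-1$ copies of the original state $\omega$, do not depend on $\theta_1,\dots,\theta_{r-1}$. Averaging over these parameters yields
$$f_r(\omega)\geq m-35\beta+\sum_xp_xf_{r-1}(\omega_x),$$
and the claim follows.

Now let $\iota^{\otimes r}\xi$ be a unit vector of $V^{\otimes r}$, and let $\omega$ be the reduced state of $\xi$ on $A^{\otimes r}$. The reduced state of $\iota^{\otimes r}\xi$ on the first factor is block diagonal in $(\theta_1,\dots,\theta_r)$, with uniform weights. Using $H(B^{\otimes r}\Sigma^{\otimes r})\geq H(B^{\otimes r})-16sr$ in each block, we obtain
$$H(\iota^{\otimes r}\xi)\geq rs+f_r(\omega)-16sr\geq r(m-35\beta-15s).\qedhere$$
\end{proof}

\subsection{Positive partial transpose}

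We add to $\rho_V$ a small separable term, following the construction of bound entangled states with secret key in \cite{hphh}. The matrix $T$ is taken from there too. The next lemma is the reason for using Clifford unitaries. We write $|Z^*|=(ZZ^*)^{1/2}$.

\begin{lemma}\label{lem:clifford}
If $U$ is a Clifford unitary on $B\otimes B'$, there is a separable operator $\sigma\geq|(U^\Gamma)^*|$ with $\Tr\sigma\leq4^m$.
\end{lemma}

\begin{proof}
Put $Z=U^\Gamma$. Comparing matrix entries shows that $4^{-m}ZZ^*$ is the reduced density matrix of $(U\otimes\I)\Omega$ on the output copy of $B$ and the input copy of $B'$. Hence $ZZ^*=\sum_{g\in\mathcal G}g=|\mathcal G|\,\Pi$, where $\mathcal G$ is a stabilizer group and $\Pi$ is the projection onto its fixed space.

Each $g\in\mathcal G$ has the form $\pm g_B\otimes g_{B'}$. Commutation of the factors $g_B$ defines an alternating bilinear form on the $\F_2$-vector space $\mathcal G$. This form has an isotropic subspace $\mathcal G_0$ with $|\mathcal G_0|\geq|\mathcal G|^{1/2}$. For $g\in\mathcal G_0$ the factors $g_B$ commute with each other. So do the factors $g_{B'}$, because $\mathcal G$ is abelian.

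The projection $\Pi_0$ onto the fixed space of $\mathcal G_0$ is therefore diagonal in a product basis, and hence separable. It satisfies $\Pi_0\geq\Pi$ and $\Tr\Pi_0=4^m/|\mathcal G_0|$. We take $\sigma=|\mathcal G|^{1/2}\,\Pi_0$.
\end{proof}

\begin{proposition}\label{prop:ppt}
There is a state $\rho$ on $\C^{d_0}\otimes\C^{d_0}$ with
$$\rho^\Gamma\geq0,\qquad I(\rho)\leq2s+2,\qquad E_C(\rho)\geq h^\infty(V)-2s-1.$$
\end{proposition}

\begin{proof}
We have $T^\Gamma=\sum_{i,j}(-1)^{ij}\ket{ii}\bra{jj}$. So $|(T^\Gamma)^*|=\sqrt2\,(\proj{00}+\proj{11})$, which is separable and has trace $2^{-1/2}\cdot4$. For $\theta\neq\theta'$, the operator $T_\theta T_{\theta'}$ is a tensor product of identities and of at least $4s$ copies of $T$. Combining this with Lemma \ref{lem:clifford}, we find separable operators
$$\sigma_{\theta\theta'}\geq|(Y_{\theta\theta'}^\Gamma)^*|,\qquad\Tr\sigma_{\theta\theta'}\leq2^{-2s}N=N/D^2 .$$
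Set
$$\tau=\frac1{DN}\sum_{\theta\neq\theta'}\proj{\theta\theta'}\otimes\sigma_{\theta\theta'},\qquad\e=\Tr\tau\leq\frac1D,\qquad\rho=\frac{\rho_V+\tau^\Gamma}{1+\e}.$$
Since $\tau$ is separable, $\rho$ is a state.

By \eqref{eq:rhoV}, the operator $DN(\rho_V^\Gamma+\tau)$ is a direct sum. It has an identity block for each $\ket{\theta\theta}$. For each pair $\ket{\theta\theta'},\ket{\theta'\theta}$ with $\theta\neq\theta'$, it has the block
$$\begin{pmatrix}\sigma_{\theta\theta'}&Z\\Z^*&\sigma_{\theta'\theta}\end{pmatrix}\geq\begin{pmatrix}|Z^*|&Z\\Z^*&|Z|\end{pmatrix}\geq0,\qquad Z=Y_{\theta\theta'}^\Gamma .$$
Here we used $Y_{\theta'\theta}^\Gamma=Z^*$. Thus $\rho^\Gamma\geq0$.

By concavity, the entropy of $\rho$ is at least $(1-\e)\log N$. Since $\e\log d_0\leq1$, we get
$$I(\rho)\leq2\log d_0-(1-\e)\log N\leq2s+2.$$

Finally, $\rho_V$ is supported where $\theta=\theta'$, and $\tau^\Gamma$ is supported where $\theta\neq\theta'$. With $2s$ maximally entangled pairs of qubits, the first party can teleport $\Theta$ to the second, who measures the projection $\sum_\theta\proj{\theta\theta}$ and teleports $\Theta$ back. This turns $\rho$ into $\rho_V$ with probability $1/(1+\e)$, and both parties learn whether it did. Do this on each of $r$ copies and discard the failures. Subadditivity and monotonicity of $E_F$, together with \eqref{eq:support}, give
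$$E_F(\rho^{\otimes r})+2sr\geq\frac r{1+\e}\,h^\infty(V)\geq r\big(h^\infty(V)-1\big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\mu=\log d$. Let $m$ be the largest multiple of $J$ with $m\leq\mu-3400J\log^2\mu$, and let $\beta=m/J$. For large $d$ we have $m\geq\mu/2$ and $J\leq\beta$, uniformly in the allowed range of $J$. By \eqref{eq:seed}, $\log d_0=m+17s\leq\mu$. So we may embed $\C^{d_0}$ in $\C^d$, which changes none of the quantities in the statement.

Both $s$ and $\mu-m$ are $O(J\log^2\mu)$. Moreover $\beta\leq\mu/J$ and $J\log^2\mu\leq\mu/J$. Part (1) now follows from $\dim V\geq4^m$ and Proposition \ref{prop:entropy}. Part (2) follows from Propositions \ref{prop:entropy} and \ref{prop:ppt}.
\end{proof}

\section{Properties of the subspace and of its channel}\label{sec:properties}

In this section $V$ and $\rho$ are those constructed above, with $J=\lceil\log\log d\rceil$.

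\subsection{Preliminary observations}\label{sec:prelim}

The relative entropy of entanglement is at most the mutual information. The distillable key is at most the squashed entanglement, which is at most half the mutual information \cite{csw}. For the state $\rho$, all these quantities are therefore $O((\log\log d)^3)$.

The proof of Proposition \ref{prop:entropy} had to use the von Neumann entropy, for a reason observed by Hayden and Winter \cite{hw}. Let $V_0\subset\C^d\otimes\C^d$ be any subspace, of relative dimension $t$. The product vector $\Omega\otimes\Omega$, with one factor held by each party, has a projection of squared norm $t$ on $V_0\otimes\overline{V_0}$. So this space contains a unit vector whose reduced density matrix has an eigenvalue at least $t$. Its R\'enyi entropies of order at least two are then at most $2\log(1/t)$.

Hence no lower bound on these entropies that is additive under tensor products and invariant under complex conjugation can exceed $\log(1/t)$. When the marginals are maximally mixed, $\log(1/t)$ is exactly the mutual information of the normalized projection onto $V_0$.

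\subsection{Study of the capacities}

Let $\Phi$ be the channel with input space $V$ that discards the second factor. We write $C(\Phi)$ for its classical capacity and $C_{\mathrm{ea}}(\Phi)$ for its entanglement-assisted classical capacity. We write $C_{\mathrm{env}}(\Phi)$ for the classical capacity when the receiver and the holder of the discarded factor decode together by LOCC. Winter \cite{winter-env} proved that every channel satisfies $C_{\mathrm{env}}\geq\frac12\log(\text{input dimension})$.

\begin{corollary}
As $d\to\infty$,
$$C(\Phi)=o(\log d),\qquad C_{\mathrm{ea}}(\Phi)=(2-o(1))\log d,\qquad C_{\mathrm{env}}(\Phi)=\big(\tfrac12+o(1)\big)\log\dim V .$$
\end{corollary}

\begin{proof}
By concavity, every output of $\Phi^{\otimes r}$ has entropy at least $r\,h^\infty(V)$. The Holevo bound then gives $C(\Phi)\leq\log d-h^\infty(V)$.

The capacity $C_{\mathrm{ea}}$ is the maximal mutual information between the output and a purification of the input \cite{wilde}. It is at most $2\log d$, and the input $\rho_V$ gives the value $\log\dim V$.

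For an ensemble $(p_x,\omega_x)$ of states on $A_1\otimes A_2$ with average $\bar\omega$, any LOCC measurement yields at most
$$H(A_1)_{\bar\omega}+H(A_2)_{\bar\omega}-\sum_xp_xH(A_1)_{\omega_x}$$
bits of information about $x$ \cite{bhss}. For codewords supported in $V^{\otimes r}$, this is at most $r(2\log d-h^\infty(V))$. Fano's inequality gives $C_{\mathrm{env}}(\Phi)\leq(1+o(1))\log d$. Since $\log\dim V=(2-o(1))\log d$, this matches Winter's lower bound.
\end{proof}

Winter's conditional result also covers decoding by measurements with positive partial transpose. We claim only the LOCC case.

\begin{remark}
Our subspaces are not distributed according to the invariant measure. We do not determine the entanglement cost of the random states of \cite{hlw}, or the value of $h^\infty$ for the random subspaces of \cite{bcn}. By the arguments above, it would suffice to prove analogues of Proposition \ref{prop:bounded} for these models. We also do not know whether a cost of $(1-\e)\log d$ on $\C^d\otimes\C^d$ is compatible with a mutual information bounded in terms of $\e$ alone.
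\end{remark}

\end{document}
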